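\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prb}[thm]{Problem}
\newdefinition{rem}{Remark}[section]
\newproof{pf}{Proof}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\begin{frontmatter}

\title{Irreducible components of the Koopman representation of the mapping class group on character varieties of compact simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goldman asked for the decomposition into irreducibles of the representation of the mapping class group of a closed surface $\Sigma$ in $L^2(\Hom(\pi_1\Sigma,G)/G)$, where $G$ is a compact Lie group. We find it for every compact simple simply connected $G$, provided the genus is at least a constant $g_0(G)$. On the functions of mean zero the commutant is the invariant part of the group algebra of the finite group $H^1(\Sigma;Z(G))\rtimes\Out(G)$. For ${\rm SU}(n)$, $n\geq3$, there are two irreducible components for each divisor of $n$. For $G_2$, $F_4$ and $E_8$ the representation is irreducible. Following a method of Kosyak, we show that the von Neumann algebra of the representation contains many multiplication operators. Surfaces of small genus are not treated.
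\end{abstract}

\end{frontmatter}

\tableofcontents

\section{Introduction}

\subsection{The Koopman representation for an invariant measure}
Let a countable group $\Gamma$ act on a probability space $(X,\mu)$ and preserve $\mu$. The {\it Koopman representation} $U_\varphi f=f\circ\varphi^{-1}$ acts in $H=L^2(X,\mu)$ and leaves invariant the subspace $H_0$ of functions of mean zero. Ergodicity and weak mixing exclude finite-dimensional invariant subspaces of $H_0$, but they give no information about the infinite-dimensional ones. Vershik \cite[Problem 4]{Ver} asked when $H_0$ is irreducible. More is known for quasi-invariant measures. For instance, many boundary representations are irreducible \cite{BM}, including that of the mapping class group \cite{Ma}.

\subsection{Character varieties and Goldman's problem}
Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, with fundamental group $\pi$ and mapping class group $\Gamma$. For a compact Lie group $G$ the space $X=\Hom(\pi,G)/G$ carries a finite $\Gamma$-invariant symplectic volume \cite{Go84}. The action is ergodic on each component. This was proved by Goldman \cite{Go97} when the simple factors of $G$ have rank one, and by Pickrell and Xia \cite{PX1,PX2} in general. The next question appears in the collection of problems on mapping class groups.

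\begin{prb}[Goldman {\cite[\S2.2]{Go06}}]
\label{p.Gol}
Find the decomposition of $H_0$ into irreducible representations of $\Gamma$.
\end{prb}

For $G={\rm U}(1)$ the group $\Gamma$ permutes a Fourier basis, and the problem reduces to a description of orbits \cite{Go06,AV}. For $G={\rm SU}(n)$, Goldman \cite{Go05} proved that $H_0$ is reducible. As far as we know, for a simple group of rank at least two it was not known whether $H_0$ has any irreducible subrepresentation.

We solve Problem~\ref{p.Gol} for all compact simple simply connected groups in large genus (Theorem~\ref{t.main} and Corollary~\ref{c.main}). The lower bound for the genus depends only on $G$, and we do not compute it. The cases of small genus, of groups with several simple factors, and of topologically nontrivial bundles are left open. A restriction of the same kind, on the number of generators, occurs in recent work on the action of $\Aut(F_n)$ on $G^n$ \cite{CDM}.

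\subsection{The commutant and the centralizer}
Kosyak \cite{Kos} compares the commutant of a Koopman representation with the algebra generated by the transformations of $X$ that commute with the action. The two differ in general. He proves the expected irreducibility criterion for ${\rm GL}_0(2\infty,{\mathbb R})$ acting on one or two rows of independent Gaussian variables. His proof approximates multiplication operators by weighted sums of quadratic expressions in the generators. The errors cancel because different terms involve independent coordinates. This gives a maximal abelian subalgebra, and ergodicity finishes the argument.

We use the same scheme. Our group is discrete and $X$ has finite dimension, so there are neither generators nor infinitely many coordinates. We sum instead over high powers of many commuting Dehn twists, and the independence comes from the handles of the surface. The link between Dehn twists and torus actions is due to Goldman \cite{Go86,Go97}. For the subgroup of $\Gamma$ acting trivially on $H^1(\Sigma;Z(G))$, our result says that the commutant in $H_0$ is generated by centralizing transformations, as in Kosyak's conjecture.

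\section{Representations of the mapping class group}

\subsection{The main theorem}
From now on $G$ is compact, simple and simply connected, with Lie algebra ${\mathfrak g}$ and centre $Z$. Put $m=|Z|$. The measure $\mu$ is the normalized symplectic volume on $X$, and $E$ is the projection of $H$ onto the constants.

The group $V=\Hom(\pi,Z)$ acts on $X$ by pointwise multiplication, and $\Out(G)$ acts by composition. Together they give a measure-preserving action of the finite group
$$
{\mathcal S}=V\rtimes\Out(G).
$$
The group $\Gamma$ commutes with $\Out(G)$ and normalizes $V$, so it acts on ${\mathbb C}[{\mathcal S}]$ by conjugation. The action of ${\mathcal S}$ on $X$ is free almost everywhere. Indeed, a nontrivial element acts on the conjugacy class of some standard generator of $\pi$ by a nontrivial affine symmetry of the alcove, whose fixed set is null. Hence ${\mathbb C}[{\mathcal S}]$ acts faithfully on $H_0$. We write $H=\bigoplus_vH^v$ for the decomposition by the characters $v\in\hat V=H_1(\Sigma;\hat Z)$.

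\begin{thm}
\label{t.main}
There is a number $g_0(G)$ with the following property. Let $g\geq g_0(G)$, and let $\Gamma_1\subset\Gamma$ be a subgroup containing a nonzero power of the Dehn twist about every nonseparating simple closed curve. Then the commutant of $U(\Gamma_1)$ in $H_0$ is the algebra ${\mathbb C}[{\mathcal S}]^{\Gamma_1}$ of elements fixed by $\Gamma_1$.
\end{thm}

The theorem applies to $\Gamma$ and to all its subgroups of finite index.

\begin{cor}
\label{c.main}
Let $g\geq g_0(G)$.

(i) We have $H_0=\bigoplus_W H_W\otimes W$, where $W$ runs over the simple modules of the finite-dimensional algebra ${\mathbb C}[V]^\Gamma\rtimes\Out(G)$, and the $H_W$ are pairwise inequivalent irreducible representations of $\Gamma$.

(ii) Let $G={\rm SU}(n)$, $n\geq3$. For a divisor $k$ of $n$, let $H_{(k)}$ be the sum of the spaces $H^v\cap H_0$ with $v$ of order $k$. Let $H^\pm_{(k)}$ be the eigenspaces in $H_{(k)}$ of the involution $f(\rho)\mapsto f(\bar\rho)$. The spaces $H^\pm_{(k)}$ are irreducible and pairwise inequivalent, and their sum is $H_0$.

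(iii) The ${\mathcal S}$-invariant functions of mean zero form an irreducible representation. In particular, $H_0$ is irreducible for $G=G_2,F_4,E_8$.
\end{cor}
\begin{pf}
Part (i) is the double commutant theorem. In (ii), the orbit of $v\in H_1(\Sigma;{\mathbb Z}/n)$ under $\Gamma$ is determined by the order of $v$, and $\Out(G)$ acts by $v\mapsto-v$. So the commutant is abelian, and its minimal projections are those onto the $H_{(k)}^\pm$. For (iii), the average over ${\mathcal S}$ is a minimal projection of ${\mathbb C}[{\mathcal S}]$ and is fixed by $\Gamma$.
\qed\end{pf}

\subsection{The measure, the twists and ergodicity}
Let $x_i,y_i$, $1\leq i\leq g$, be standard generators of $\pi$. We use the same letter for a based loop and for its value under $\rho\in\Hom(\pi,G)$. For a connected subsurface $S$, the conjugacy class of the restriction of $\rho$ is denoted by $[\rho|S]$. An irreducible representation $\tau$ of $G$ has character $\chi_\tau$ and dimension $d_\tau$.

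The measure $\mu$ is the image of the probability measure $\nu$ on $\Hom(\pi,G)$ proportional to $\delta(\prod[x_i,y_i])\prod dx_i\,dy_i$ \cite{Wit,Sen}. Suppose that $S$ has boundary curves $\partial_1,\dots,\partial_k$ and a connected complement of genus $g'\geq2$. Then the values of $\rho$ on a free basis of $\pi_1(S)$ have a density with respect to Haar measure which is proportional to
\begin{equation}
\label{dens}
\sum_\tau d_\tau^{\,2-2g'-k}\prod_{j=1}^k\chi_\tau(\partial_j),
\end{equation}
see \cite{Wit}. Fix $g_1\geq2$ with $\sum_{\tau\neq1}d_\tau^{2-2g_1}\leq1/2$. For $g'\geq g_1$ the sum (\ref{dens}) lies between $1/2$ and $3/2$. We also recall that almost every element of $G$ generates a dense subgroup of a maximal torus, and that almost every pair generates a dense subgroup of $G$ (see \cite{Gel}).

Fix an invariant inner product on ${\mathfrak g}$, a maximal torus ${\mathbb T}$ and an open alcove. A regular element of $G$ has the form $a=u\exp(\theta(a))u^{-1}$ with $\theta(a)$ in the alcove. For a weight $\lambda$ put $Y_\lambda(a)=\Ad(u)\lambda$.

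Let $\gamma$ be an oriented essential simple closed curve. The law of $\theta(\gamma)$ is absolutely continuous. Cutting along $\gamma$ and regluing by $utu^{-1}$, $t\in{\mathbb T}$, defines a measure-preserving action of ${\mathbb T}$ on $X$, and the actions for disjoint curves commute \cite{Go86}. On the functions of weight $\lambda$ for this action, the Dehn twist $T_\gamma$ is the multiplication by $e^{i\langle\lambda,\theta(\gamma)\rangle}$. Hence every nonzero power of $T_\gamma$ has the same fixed space, namely the space of weight zero. Let $P_\gamma$ be the projection onto it. The operators $P_\gamma$ and $T_\gamma^m$ commute with ${\mathcal S}$.

Suppose that a path $b$ crosses disjoint curves $a_1,\dots,a_k$ once each, in this order. Orient the $a_i$ suitably and join them to the initial point along $b$. Then the product of the twists $T_{a_i}^{n_i}$ acts by
\begin{equation}
\label{twist}
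b\mapsto a_1^{n_1}\cdots a_k^{n_k}\,b.
\end{equation}

Define the von Neumann algebra
$$
{\mathfrak A}=(P_\gamma\mid\gamma\text{ is nonseparating})''.
$$
It is normalized by $\Gamma$ and contained in $U(\Gamma_1)''$.

\begin{lem}
\label{l.erg}
Let $S\subset\Sigma$ be a subsurface whose components have genus at least two. Let $E_S\in{\mathfrak A}$ be the infimum of the $P_\gamma$ over the curves $\gamma$ which are nonseparating in a component of $S$. Then $\ran E_S$ is fixed by $\Mod(S)$, including the boundary twists, and it consists of the functions of the classes $[\rho|S']$, where $S'$ runs over the components of the complement of $S$.
\end{lem}
Annuli are allowed among the components $S'$.
\begin{pf}
The twists in question generate $\Mod(S)$ \cite[Ch.~4]{FM}. A function in $\ran E_S$ is therefore fixed by the boundary twists, and so by the tori that act by regluing along $\partial S$. Thus it depends only on the classes of the restrictions of $\rho$ to the components of $S$ and of its complement. For a surface of genus at least two with prescribed conjugacy classes on the boundary, the mapping class group is ergodic on each component of the character variety \cite{PX1,PX2}. This variety is connected because $G$ is simply connected \cite{AMM}. Fubini's theorem gives the assertion.
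\qed\end{pf}
In particular $E=E_\Sigma\in{\mathfrak A}$.

\begin{rem}
{\it The idea of the proof.} Let $e$ be a curve that bounds a torus with one hole. The argument has three parts.

1) We find operators $B_t\in{\mathfrak A}$ which vanish unless $F(e)>t$, where $F$ is a nonconstant function on $G$. Weighted sums of twisted vectors from $\ran B_t$ approximate essentially arbitrary functions on the set $\{F(e)>t\}$. It follows that ${\mathfrak A}$ contains the multiplication by $F(e)$ off a small subspace.

2) As $e$ varies, the functions $F(e)$ generate $L^\infty(X/{\mathcal S})$, which is maximal abelian up to the finite group ${\mathcal S}$.

3) The measure $\mu$ is ergodic.
\end{rem}

\section{The proof of Theorem~\ref{t.main}}
We state three lemmas and deduce the theorem from them. They are proved in Section~\ref{s.proofs}. All lower bounds imposed on $g$ depend only on $G$, and $g_0(G)$ is the largest of them.

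\subsection{The operators $B_t$}
Let $h=2+h_1+2h_2$, where $h_1,h_2\geq g_1$ will be chosen in Lemma~\ref{l.B}. Let $R$ be the subsurface with one boundary curve that carries the first $h$ handles. The base point lies on $\partial R$. Write $\rho=(q,\omega)$, where $q=(x_1,y_1,\dots,x_h,y_h)$ and $\omega$ is the list of the remaining generators. Put
$$
e=[x_1,y_1],\qquad c_0=[x_1,y_1]\cdots[x_h,y_h].
$$
Let $R_0$, in the interior of $R$, be the torus with one hole bounded by $e$. Put $\Sigma'=\Sigma\setminus R_0$, $\Gamma'=\Mod(\Sigma')$ and $E'=E_{\Sigma'}$. Thus $E'$ is the conditional expectation given $[\rho|R_0]$.

Partition $G^{2h}$ into the {\it fibres}
$$
{\mathcal F}(q)=\{q'\mid c_0(q')=c_0(q),\ (x_1',y_1',x_2')\text{ is conjugate to }(x_1,y_1,x_2)\}.
$$
Let $\nu_q$ be the conditional Haar measure on ${\mathcal F}(q)$. The conditional law of $\omega$ given $q$ depends only on $c_0$, and so does the density of $q$. Hence $\nu_q$ is also the conditional law of $q$ given $\omega$ and the fibre.

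\begin{lem}
\label{l.B}
For suitable $h_1,h_2$ depending only on $G$, there are a continuous $\Aut(G)$-invariant function $F\geq0$ on $G$ and operators $B_t\in{\mathfrak A}$, $t>0$, with the following properties.

(a) $F(e_0)<F(1)$ for some commutator $e_0\in G$.

(b) $(B_tf)(q,\omega)=\int k_t(q,q')f(q',\omega)\,d\nu_q(q')$. The kernel is continuous, and it does not change when coordinates of $q$ or $q'$ are multiplied by central elements.

(c) The functions in $\ran B_t$ are orthogonal to $\ran E'$ and vanish outside $\{F(e)>t\}$.

(d) If $F([x_1,y_1])>t$, then $k_t(q,q)>0$ on a nonempty open set of values of the other coordinates of $q$.
\end{lem}

\subsection{Approximation by twisted vectors}
Denote the loops $e,x_2,y_2,\dots,x_h,y_h$ by $\alpha_1,\dots,\alpha_{2h-1}$. They are represented by disjoint arcs in $R\setminus R_0$ with ends on $\partial R$. Replace each arc by a {\it bundle} of $2p$ parallel copies, so that there are $M=2p(2h-1)$ copies in all. Join the two ends of each copy by a thin band attached to $\partial R$ from outside. This gives an oriented surface $\tilde R\supset R$. For $g\geq h+M+g_1+2$ it embeds in $\Sigma$ with a connected complement of genus at least $g_1+2$.

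The copies, closed up by the cores of the bands, form disjoint simple closed curves $a_1,\dots,a_M$ in $\Sigma'$. Their union does not separate $\Sigma'$, because every component of $\tilde R\setminus(R_0\cup\bigcup a_i)$ meets $\partial\tilde R$. Join the $a_i$ to the base point along $\partial R$. A curve of the bundle $l$ then has the form $a_i=\alpha_l\xi_i$, where $\xi_i$ is a loop outside $R$. The coordinates of $q$ and the $\xi_i$ form a free basis of $\pi_1(\tilde R)$. By (\ref{dens}),
\begin{equation}
\label{indep}
\begin{array}{l}
\text{the law of $(q,a_1,\dots,a_M)$ has a density with respect to Haar}\\
\text{measure which is bounded above and away from zero.}
\end{array}
\end{equation}

For $n\in{\mathbb Z}^M$ put $T^n=\prod_iT_{a_i}^{mn_i}$, and put $\Pi=\prod_i(1-P_{a_i})$. For $\lambda=(\lambda_1,\dots,\lambda_M)$ let $f_\lambda$ be the component of $f$ that has weight $\lambda_i$ along $a_i$ for every $i$. Let $V_0\subset V$ consist of the homomorphisms that are trivial on all standard generators except $y_2,x_3,y_3,\dots,x_h,y_h$.

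\begin{lem}
\label{l.approx}
Let $p$ be sufficiently large, depending only on $G$. Suppose that $f\in\ran\Pi$ is $V_0$-invariant and orthogonal to $T^n\ran B_t$ for all $n\in{\mathbb Z}^M$. Then every $f_\lambda$ vanishes almost everywhere on the set $\{k_t(q,q)>0\}$.
\end{lem}

This is the counterpart of the approximation lemmas of \cite{Kos}. It produces the multiplication operators that we need.

\begin{lem}
\label{l.mult}
The operator $F(e)(1-E')$ belongs to ${\mathfrak A}$.
\end{lem}
\begin{pf}
Let $Q_t$ be the projection onto the closed span of $U(\Gamma')\ran B_t$. Then $Q_t\in{\mathfrak A}$, and $Q_t\leq1_{\{F(e)>t\}}(1-E')$ by Lemma~\ref{l.B}(c). It suffices to prove equality and integrate over $t>0$. So we must show that
$$
{\mathcal N}=\ran\big(1_{\{F(e)>t\}}-Q_t\big)
$$
lies in $\ran E'$.

The space ${\mathcal N}$ is invariant under $\Gamma'$ and $V$. We may therefore treat each ${\mathcal N}^v={\mathcal N}\cap H^v$ separately. It is invariant under $T_\gamma^m$ and $P_\gamma$ for all $\gamma\subset\Sigma'$. Fix a subsurface $Y$ of genus two with one boundary curve, disjoint from $\tilde R$. The group $\hat Z$ has at most two generators, and any two integral homology classes of $\Sigma'$ can be moved into $H_1(Y)$ by $\Gamma'$. So we may assume that $v$ is carried by $R_0\cup Y$. Then $V_0$ acts trivially on $H^v$.

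{\it Step 1: $\Pi{\mathcal N}^v=0$.} Fix $\lambda$, and let $A_\lambda$ be the essential union of the supports of the $f_\lambda$ with $f\in\Pi{\mathcal N}^v$. It lies in $\{F(e)>t\}$. By Lemma~\ref{l.approx} it is disjoint from $\{k_t(q,q)>0\}$, up to a null set. It is invariant under $T_\gamma^m$ whenever $\gamma$ is disjoint from $R_0$ and from the $a_i$. By Lemma~\ref{l.erg}, its indicator is a function of $[\rho|R_0]$ and $\theta(a_1),\dots,\theta(a_M)$. Now (\ref{indep}) and Lemma~\ref{l.B}(d) show that $A_\lambda$ is null.

{\it Step 2: ${\mathcal N}^v\subset\ran E_S$, where $S=\Sigma'\setminus Y$.} Suppose that $f\in{\mathcal N}^v$ and $E_Sf\neq f$. There is a nonseparating curve $a_1'$ in $S$ with $(1-P_{a_1'})f\neq0$. Assume that we have found disjoint curves $a_1',\dots,a_i'$, $i<M$, whose union does not separate $S$, such that
$$
f_i=(1-P_{a_1'})\cdots(1-P_{a_i'})f\neq0.
$$
The function $f_i$ is not fixed by the twist about $a_1'$, which is a boundary twist of the cut surface. By Lemma~\ref{l.erg}, the cut surface contains a nonseparating curve $a'_{i+1}$ with $(1-P_{a'_{i+1}})f_i\neq0$. We continue up to $i=M$. Some $\varphi\in\Mod(S)$ maps the $a_i'$ to the $a_i$. It fixes $v$, so $U_\varphi f\in{\mathcal N}^v$ and $\Pi U_\varphi f\neq0$. This contradicts Step 1.

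{\it Step 3.} By Step 2, every $f\in{\mathcal N}^v$ is a function of $[\rho|R_0]$ and $[\rho|Y]$. Let $y$ be one of the four standard generators of $\pi_1(Y)$. Choose a simple closed curve $\gamma\subset\Sigma'$ that crosses $y$ once, misses the other three generators, and runs once through a handle outside $Y$. The twist $T_\gamma^m$ replaces $y$ by $\gamma^{m}y$ and fixes the other three. By (\ref{dens}), the joint law of $\gamma^m$ and the generators of $R_0$ and $Y$ is equivalent to Haar measure. Since $T_\gamma^mf\in{\mathcal N}^v$ is again a function of $[\rho|R_0]$ and $[\rho|Y]$, the function $f$ does not depend on $y$. This holds for all four generators, so $f\in\ran E'$.
\qed\end{pf}

\subsection{The commutant}
\begin{lem}
\label{l.sep}
For large $g$, the functions $F(e)$, where $e$ runs over all curves bounding a torus with one hole, generate the von Neumann algebra $L^\infty(X/{\mathcal S})$.
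\end{lem}

We now prove Theorem~\ref{t.main}. Let $A$ be a bounded operator in $H$ commuting with $U(\Gamma_1)$. Then $A\in{\mathfrak A}'$. For a Borel set $I\subset{\mathbb R}$ put $\epsilon_I=1_I(F(e))$. By Lemma~\ref{l.mult}, $A$ commutes with $E'$ and with $\epsilon_I(1-E')$. Hence
\begin{equation}
\label{offdiag}
\epsilon_IA\epsilon_J=E'\epsilon_IA\epsilon_JE'\qquad\text{if }I\cap J=\emptyset.
\end{equation}

Take a second torus with one hole, $R_0^*$, disjoint from $R_0$, and let $\epsilon^*_I$ be its projections. By (\ref{dens}), the joint law of $[\rho|R_0]$ and $[\rho|R_0^*]$ is equivalent to the product of their laws. Choose disjoint $I,J$ and disjoint $I^*,J^*$ for which all four projections are nonzero. This is possible by Lemma~\ref{l.B}(a). Consider
$$
C=\epsilon^*_{I^*}\epsilon_I\,A\,\epsilon_J\epsilon^*_{J^*}.
$$
By (\ref{offdiag}), a function in $\ran C$ is $\epsilon^*_{I^*}$ times a function of $[\rho|R_0]$. It is also $\epsilon_I$ times a function of $[\rho|R_0^*]$. So it is a multiple of $\epsilon_I\epsilon^*_{I^*}$. The same argument applies to the adjoint of $C$. Therefore $C=c\,\epsilon^*_{I^*}\epsilon_IE\epsilon_J\epsilon^*_{J^*}$ for a scalar $c$.

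The projections $\epsilon^*_{I^*}$ and $\epsilon^*_{J^*}$ are injective on $\ran E'$. Together with (\ref{offdiag}) this gives $\epsilon_I(A-cE)\epsilon_J=0$. By symmetry, $\epsilon^*_{I^*}(A-cE)\epsilon^*_{J^*}=0$, so $c$ does not depend on $I,J$. Thus for each $e$ there is a number $c(e)$ such that $A-c(e)E$ commutes with $F(e)$.

Let $e_1,e_2$ be any two such curves, and let $\epsilon_1,\epsilon_2$ be nontrivial spectral projections of $F(e_1),F(e_2)$. They commute, so $[[A,\epsilon_1],\epsilon_2]=[[A,\epsilon_2],\epsilon_1]$, and the same holds for $E$. Hence
$$
(c(e_1)-c(e_2))\,[[E,\epsilon_1],\epsilon_2]=0.
$$
The double commutator has the kernel $(\epsilon_1(\rho)-\epsilon_1(\rho'))(\epsilon_2(\rho)-\epsilon_2(\rho'))$, which is nonzero since both indicators are nonconstant. So $c(e)=c$ is independent of $e$.

By Lemma~\ref{l.sep}, $A-cE$ commutes with $L^\infty(X/{\mathcal S})$. As ${\mathcal S}$ acts freely, there is a unique expansion
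$$
A-cE=\sum_{\sigma\in{\mathcal S}}f_\sigma\,\sigma,\qquad f_\sigma\in L^\infty(X).
$$
For every nonseparating $\gamma$, some nonzero power of $T_\gamma$ commutes with $A$, $E$ and ${\mathcal S}$. It therefore fixes each $f_\sigma$, and the $f_\sigma$ are constant by Lemma~\ref{l.erg}. So the restriction of $A$ to $H_0$ lies in ${\mathbb C}[{\mathcal S}]$. This algebra acts faithfully on $H_0$, and Theorem~\ref{t.main} follows. \qed

\section{The proofs of the lemmas}
\label{s.proofs}

\subsection{The proof of Lemma~\ref{l.B}}
Let $R_1\supset R_0$ be the torus with two holes that carries $x_1,y_1,x_2$. Its boundary curves are $c=x_2$ and $c'=ex_2$. Let $s_1$ be the product of the first $2+h_1$ commutators $[x_i,y_i]$, and let $s_2$ be the product of the first $2+h_1+h_2$. Each of the curves $s_i$ cuts $R\setminus R_1$ into two pieces of genus at least two. By Lemma~\ref{l.erg}, the conditional expectation $E_i$ given $[\rho|R_1]$, $[\rho|\Sigma\setminus R]$ and the class of $s_i$ belongs to ${\mathfrak A}$. Put
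$$
K=E_1E_2E_1,\qquad B_t=(K-t)_+(1-K).
$$

The Haar mean of $\tau([x,y])$ is $d_\tau^{-2}I$, and $s_1$ is the product of $c'y_2c^{-1}y_2^{-1}$ and $h_1$ commutators. Hence, under $\nu_q$, the conjugacy classes of $s_1,s_2$ have a joint density $\varrho$ proportional to ${\mathsf a}(s_1){\mathsf C}(s_1,s_2){\mathsf C}(s_2,c_0)$, where
$$
{\mathsf a}(s)=\sum_\tau d_\tau^{-1-2h_1}\overline{\chi_\tau(c')}\chi_\tau(c)\chi_\tau(s),\qquad
{\mathsf C}(s,s')=\sum_\tau d_\tau^{-2h_2}\overline{\chi_\tau(s)}\chi_\tau(s').
$$
Both series lie between $1/2$ and $3/2$. Let $\varrho_1,\varrho_2$ be the marginal densities, and put $r=\varrho/(\varrho_1\varrho_2)$.

On a fibre, $K$ acts in the space of class functions of $s_1$ with the weight $\varrho_1$. Its kernel $\int r(s,s_2)r(s',s_2)\varrho_2(s_2)\,ds_2$ is positive and continuous in all variables, including $c,c',c_0$. Thus $K$ is a compact positive contraction whose only fixed vectors are the constants. Its second eigenvalue $\kappa(c,c',c_0)$ is the squared norm of the operator with kernel $r-1$, and it is continuous. Define
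$$
F(e)=\max_{c,c_0\in G}\kappa(c,ec,c_0).
$$
This function is continuous and $\Aut(G)$-invariant.

Write $B_t=K\psi(K)K$ with $\psi$ continuous, and approximate $\psi$ uniformly by polynomials. We see that $B_t$ has a continuous kernel which depends only on $c,c',c_0,s_1(q),s_1(q')$. The density $\varrho$ does not change when $c$ and $c'$ are multiplied by the same central element. This gives (b). On a fibre, $B_t$ is a positive operator that kills the constants, and it is nonzero exactly when $\kappa>t$. In that case its kernel is positive somewhere on the diagonal. This gives (c) and (d).

It remains to prove (a). Let $d_0$ be the least dimension of a nontrivial irreducible representation, and let ${\mathcal T}$ be the set of those of dimension $d_0$. Fix $h_1$, let $h_2\to\infty$, and put $\varepsilon=d_0^{-2h_2}$. Uniformly in all variables,
$$
{\mathsf C}=1+\varepsilon\sum_{\tau\in{\mathcal T}}\overline{\chi_\tau}\otimes\chi_\tau+o(\varepsilon),\qquad\varrho_1\to{\mathsf a},\qquad\varrho_2\to1,
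$$
$$
\varepsilon^{-1}(r-1)\to\sum_{\tau\in{\mathcal T}}\Big(\overline{\chi_\tau}-\int\overline{\chi_\tau}\,{\mathsf a}\Big)\otimes\chi_\tau.
$$
Hence $\varepsilon^{-2}\kappa$ tends uniformly to the largest eigenvalue of the covariance matrix ${\mathsf Q}(c,c')$ of $(\chi_\tau)_{\tau\in{\mathcal T}}$ under the density ${\mathsf a}$.

Let $n^\upsilon_{\tau\tau'}$ be the multiplicity of $\upsilon$ in $\tau\otimes\overline{\tau'}$, for $\tau,\tau'\in{\mathcal T}$. Let $d_1$ be the least dimension of a nontrivial $\upsilon$ that occurs. Then $d_1<d_0^2$. The means of the $\chi_\tau$ contribute $O(d_0^{-4h_1})$ to ${\mathsf Q}$. So, uniformly as $h_1\to\infty$,
$$
{\mathsf Q}=I+d_1^{-1-2h_1}\big({\mathsf M}(c,c')+o(1)\big),\qquad
{\mathsf M}_{\tau\tau'}(c,c')=\sum_{d_\upsilon=d_1}n^\upsilon_{\tau\tau'}\chi_\upsilon(c')\overline{\chi_\upsilon(c)}.
$$
The matrix ${\mathsf M}(1,1)$ is symmetric, nonzero and has nonnegative entries. Its largest eigenvalue is therefore equal to its norm.

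Fix a noncentral commutator $e_0$. The elements $c$ and $e_0c$ are never both central, and $|\chi_\upsilon|<d_\upsilon$ off the centre. By compactness there is $\vartheta<1$ such that $|{\mathsf M}(c,e_0c)|\leq\vartheta\,{\mathsf M}(1,1)$ entrywise, for all $c$. Thus $\|{\mathsf M}(c,e_0c)\|\leq\vartheta\|{\mathsf M}(1,1)\|$. Taking first $h_1$ and then $h_2$ large, we get $F(e_0)<F(1)$. \qed

\subsection{Two estimates on the group $G$}
Put $|z|=\|\Ad z-I\|$. This function is subadditive, invariant under conjugation and comparable to the distance from $z$ to $Z$. Put
$$
\phi_\lambda(a)=e^{im\langle\lambda,\theta(a)\rangle}.
$$

We use the standard estimate for sublevel sets (see \cite{CCW}). Suppose that a family of real functions is bounded in $C^{k+1}$ near a compact set, and that at each point of the set some derivative of order between $1$ and $k$ is uniformly bounded away from zero. Then $\{|f-c|\leq\varepsilon\}$ has measure $O(\varepsilon^{1/k})$ in that set, uniformly in $f$ and $c$. Applying this on the unit sphere of a finite-dimensional space of real analytic functions on a compact connected manifold, we get
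\begin{equation}
\label{remez}
{\rm meas}\{|f|\leq\eta\sup|f|\}\leq C\eta^{\alpha}
\end{equation}
for all nonzero $f$ in the space, with some $C,\alpha>0$.

\begin{lem}
\label{l.small1}
Let $\lambda,\lambda'$ be nonzero weights and let ${\mathcal K}$ be a compact set of regular elements. There is $C$ such that for $z\notin Z$ and $\varepsilon>0$,
$$
{\rm Haar}\{a\in{\mathcal K}\mid za\in{\mathcal K},\ |\phi_{\lambda'}(za)-\phi_\lambda(a)|\leq\varepsilon\}\leq C(\varepsilon/|z|)^{1/2}.
$$
\end{lem}
\begin{pf}
The set is covered by a bounded number of sets $\{|\Delta_z-c|\leq C\varepsilon\}$, where
$$
\Delta_z(a)=\langle\lambda',\theta(za)\rangle-\langle\lambda,\theta(a)\rangle.
$$
For variations $a\mapsto ae^{W}$, the gradient of $\Delta_z$ is $Y_{\lambda'}(za)-Y_\lambda(a)$.

Suppose that the gradient vanishes at $a$, and let $Y\neq0$ be the common value of its two terms. Both $a$ and $za$ centralize $Y$, so they preserve ${\mathfrak m}=[{\mathfrak g},Y]$. On ${\mathfrak m}$ the derivative of $Y_\lambda$ at $a$ is $-\ad Y\,(\Ad a^{-1}-1)^{-1}$, and similarly at $za$. If the Hessian of $\Delta_z$ also vanishes, then $\Ad a=\Ad(za)$ on ${\mathfrak m}$. Since ${\mathfrak g}$ is simple, ${\mathfrak m}$ generates it, and so $z\in Z$. By compactness, the lemma holds for $z$ outside any fixed neighbourhood of $Z$.

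Now let $z=\zeta e^{sW_0}$ with $\zeta\in Z$, $\|W_0\|=1$ and $s>0$ small. Multiplication by $\zeta$ acts affinely on the alcove. So there is a weight $\lambda''$ such that $\langle\lambda',\theta(\zeta a)\rangle-\langle\lambda'',\theta(a)\rangle$ is constant. If $\lambda''\neq\lambda$, the gradient of $\Delta_z$ is bounded away from zero. If $\lambda''=\lambda$, then in $C^3$
$$
\Delta_z(a)={\rm const}+s\langle Y_\lambda(a),W_0\rangle+O(s^2).
$$
Put $Y=Y_\lambda(a)$. Along the curve $e^{tW}ae^{-tW}$, the coefficient of $s$ has the derivatives $\langle[W,Y],W_0\rangle$ and $\langle[W,[W,Y]],W_0\rangle$. If both vanish for all $W$, then $[Y,W_0]=0$ and $\ad W_0\ad Y=0$. Then $W_0$ centralizes $[{\mathfrak g},Y]$, which is impossible. So the sublevel estimate with $k=2$ applies to $(\Delta_z-{\rm const})/s$.
\qed\end{pf}

\begin{lem}
\label{l.small2}
There are $C,\alpha>0$, depending only on $G$, such that for $z\notin Z$, all integers $j\neq0$ and all $\eta>0$,
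$$
{\rm Haar}\{a\mid|a^{-j}za^jz^{-1}|\leq\eta|z|\}\leq C\eta^\alpha.
$$
\end{lem}
\begin{pf}
We have $|s^{-1}zsz^{-1}|=\|\Ad(s^{-1}zs)-\Ad z\|$. The mean of $\Ad(s^{-1}zs)$ over $s\in G$ is a scalar, and $\Ad z$ has the eigenvalue $1$. Hence the supremum of this norm over $s$ is at least $|z|/2$. The matrix entries lie in a fixed finite-dimensional space of analytic functions of $s$, so (\ref{remez}) gives the lemma for $j=1$.

In general write $a=utu^{-1}$, where $u$ is Haar distributed and $t$ has a bounded density on ${\mathbb T}$. The density of $t^j$ has the same bound. Let $J$ be the Jacobian in Weyl's integration formula. Then the law of $a^j$ has density at most $C/J$ with respect to Haar measure. By (\ref{remez}) on ${\mathbb T}$, it gives mass $O(\eta_1^{\alpha_1})$ to $\{J\leq\eta_1\}$, for some $\alpha_1>0$. Both bounds are uniform in $j$. Take for $\eta_1$ a small positive power of $\eta$.
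\qed\end{pf}

\subsection{The proof of Lemma~\ref{l.approx}}
For $q'\in{\mathcal F}(q)$ put
$$
z_l=\alpha_l(q')\alpha_l(q)^{-1},\qquad|q,q'|=\max_l|z_l|.
$$
Passing from $(q,\omega)$ to $(q',\omega)$ replaces $a_i$ by $z_la_i$ for every curve of the bundle $l$.

Let $\Omega$ be the set of $\rho$ that satisfy three conditions: all the $a_i$ are regular; the images of $e$ and $x_2$ in $G/Z$ have trivial common centralizer; and $x_h,y_h$ have finite common centralizer. This set is open, invariant under conjugation and of full measure. The last condition makes $c_0$ a submersion in the variables $x_h,y_h$. So near a point of $\Omega$ the fibre is a manifold of dimension
$$
D=(2h-3)\dim G,
$$
on which $\nu_q$ has a positive smooth density that depends continuously on the point.

Let $(q,\omega)$ lie in a compact subset of $\Omega$, and let $|q,q'|\leq\delta$. By the second condition, the element that conjugates $(x_1,y_1,x_2)$ to $(x_1',y_1',x_2')$ is within $O(\delta)$ of $Z$. Hence $q'$ is within $O(\delta)$ of $\zeta q$ for some $\zeta\in V_0$. The group $V_0$ preserves each fibre and its measure. By the triangle inequality, for a compact $\Omega_1\subset\Omega$ and for {\it all} $(q,\omega)$,
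\begin{equation}
\label{ball}
\nu_q\{q'\mid(q',\omega)\in\Omega_1,\ |q,q'|\leq\delta\}\leq C\delta^D.
\end{equation}

Fix $\lambda$ with all $\lambda_i\neq0$. Fix a continuous conjugation invariant function $u$ with compact support in $\Omega$. Let ${\mathcal K}$ be an invariant compact set of regular elements that contains all values of the $a_i$ on this support. Put $\phi^n=\prod_i\phi_{\lambda_i}(a_i)^{n_i}$, so that $T^n$ is the multiplication by $\phi^n$ on the functions of weight $\lambda$. Define
\begin{equation}
\label{wN}
w_N=N^{D-M}\sum_{n\in{\mathbb Z}^M}e^{-|n|^2/2N^2}\,T^nB_t(\phi^{-n}u).
\end{equation}
The function $f$ of the lemma is orthogonal to every $w_N$. We show that the $w_N$ are bounded, and then compute their limit on $\ran\Pi$. Constants may depend on $u,\lambda,t,p$, but not on $N$. Exponents depend only on $G$ and $p$.

\medskip
{\it Step 1: reduction of the norm to a volume.} Write $T^jf=f\circ\tau_j$. Expand $\|w_N\|^2$ as a sum over pairs $n,\,n+j$. The corresponding scalar product is an integral over triples $(\rho,\rho',\rho'')$. Here $\rho$ has the law $\nu$, the point $\rho'$ is obtained from $\rho$ by resampling $q$ in its fibre, and $\rho''$ is obtained in the same way from $\tau_j\rho$. The integrand depends on $n$ only through the factor $\phi^{-n}(\rho')\phi^n(\rho'')$. We have
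$$
|n|^2+|n+j|^2=2|n+j/2|^2+|j|^2/2.
$$
Poisson summation in $n$ and the boundedness of $k_t$ and $u$ give
\begin{equation}
\label{norm}
\|w_N\|^2\leq CN^{2D-M}\sum_{j\in{\mathbb Z}^M}e^{-|j|^2/4N^2}I_j,
\end{equation}
where
$$
I_j=\int_{\rho',\rho''\in{\rm supp}\,u}\exp\Big(-cN^2\sum_i\big|\phi_{\lambda_i}(\rho'(a_i))-\phi_{\lambda_i}(\rho''(a_i))\big|^2\Big).
$$

Number the curves of each bundle in the order in which they are met along $\partial R$, and group them into $p$ consecutive pairs. Call a pair {\it active} if the entry of $j$ at its first curve is nonzero.Let $a_1,\dots,a_{2p}$ be the curves of one bundle, evaluated at $\rho$, and put $b_i=a_1^{mj_1}\cdots a_{i-1}^{mj_{i-1}}$. By (\ref{twist}), applied to the path along $\partial R$, we have $(\tau_j\rho)(a_i)=b\,b_ia_ib_i^{-1}b^{-1}$. The factor $b$ comes from the crossings before the bundle is reached and does not depend on $i$. Consequently
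$$
\rho'(a_i)=z'a_i,\qquad\rho''(a_i)\text{ is conjugate to }z''_ia_i,\qquad z_i''=b_i^{-1}z''b_i.
$$
Here $z'$ is the element $z_l$ of the first resampling, and $z''$ is conjugate to the element $z_l$ of the second.

\medskip
{\it Step 2: the volume estimate.} We claim that $I_j\leq CN^{-2D}$ if every bundle has at least $p/2$ active pairs.

Consider the larger of the two resampling distances $|\cdot,\cdot|$. By (\ref{ball}), the region where it is at most $1/N$ contributes $O(N^{-2D})$. Now let it lie in $(\delta/2,\delta]$, where $N\delta$ is a power of two. Put
$$
\varepsilon=(\delta/N)^{1/2},\qquad\Lambda=\delta/\varepsilon=(N\delta)^{1/2}.
$$
Let $A_\delta$ be the set of $\rho$ for which there exist a bundle and $z',z''\in G$ with $\delta/2\leq\max(|z'|,|z''|)\leq\delta$ such that, for all curves of the bundle,
\begin{equation}
\label{constr}
z'a_i\in{\mathcal K},\qquad z_i''a_i\in{\mathcal K},\qquad|\phi_{\lambda_i}(z'a_i)-\phi_{\lambda_i}(z_i''a_i)|\leq\varepsilon.
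\end{equation}
For $\rho\notin A_\delta$ the integrand is at most $e^{-cN\delta}$. So by (\ref{ball}) this scale contributes at most
\begin{equation}
\label{scale}
C\delta^{2D}\big(\nu(A_\delta)+e^{-cN\delta}\big).
\end{equation}

To bound $\nu(A_\delta)$ we may assume that $\Lambda$ is large. By (\ref{indep}) we may treat the $a_i$ as independent and Haar distributed. Replace $(z',z'')$ by a nearest point of an $\varepsilon$-net, which has $O(\Lambda^{2\dim G})$ points. After this, (\ref{constr}) holds with $C\varepsilon$ in place of $\varepsilon$ and with a slightly larger ${\mathcal K}$, and $\max(|z'|,|z''|)\geq\delta/4$.

Fix a point of the net and an active pair $(a_i,a_{i+1})$. Condition on $a_1,\dots,a_{i-1}$, which determine $z_i''$. Put $\eta=\delta\Lambda^{-1/2}$. There are two cases.

If $|z_i''z'^{-1}|\geq\eta$, then by Lemma~\ref{l.small1} the $i$-th condition in (\ref{constr}) has probability $O((\varepsilon/\eta)^{1/2})=O(\Lambda^{-1/4})$.

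If $|z_i''z'^{-1}|<\eta$, then $|z_i''|\geq\delta/8$. We have $z''_{i+1}=a_i^{-mj_i}z_i''a_i^{mj_i}$ with $j_i\neq0$. By Lemma~\ref{l.small2}, $|z''_{i+1}(z_i'')^{-1}|\geq2\eta$ outside an event of probability $O(\Lambda^{-\alpha/2})$. Then $|z''_{i+1}z'^{-1}|\geq\eta$, and Lemma~\ref{l.small1}, applied to $a_{i+1}$, shows that the next condition has probability $O(\Lambda^{-1/4})$.

Thus each active pair satisfies (\ref{constr}) with conditional probability $O(\Lambda^{-\beta})$, where $\beta=\min(1/4,\alpha/2)$ depends only on $G$. Hence
$$
\nu(A_\delta)\leq C\Lambda^{2\dim G-\beta p/2}.
$$
Choose $p\geq4D$ so large that $\beta p/2-2\dim G\geq4D+2$. Since $D$ depends only on $G$, so does $p$. Then $\nu(A_\delta)\leq C(N\delta)^{-2D-1}$. Summing (\ref{scale}) over $\delta$ proves the claim.

The total Gaussian weight of the remaining $j$ is $O(N^{M-p/2})=O(N^{M-2D})$, and for them we use $I_j\leq1$. Now (\ref{norm}) gives
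\begin{equation}
\label{bounded}
\sup_N\|w_N\|<\infty.
\end{equation}

\medskip
{\it Step 3: the limit.} Let $f'$ be a continuous function of weight $\lambda'$, with all $\lambda_i'\neq0$ and with compact support in the set where all $a_i$ are regular. Such functions span a dense subspace of $\ran\Pi$. By Poisson summation,
$$
\langle w_N,f'\rangle=N^D\int d\nu(q,\omega)\int d\nu_q(q')\;k_t(q',q)\,u(q,\omega)\,\overline{f'(q',\omega)}\,\Psi_N(\vartheta),
$$
where
$$
e^{i\vartheta_i}=\frac{\phi_{\lambda_i'}(z_la_i)}{\phi_{\lambda_i}(a_i)},\qquad
\Psi_N(\vartheta)=(2\pi)^{M/2}\sum_{k\in{\mathbb Z}^M}e^{-N^2|\vartheta+2\pi k|^2/2}.
$$
Fix $q,q'$ and integrate over $\omega$. Apply (\ref{indep}) and Lemma~\ref{l.small1} to the $2p$ curves of a bundle with $|z_l|=|q,q'|$. The result is $O((1+N|q,q'|)^{-p})$.

Since $p>D$, only the points $q'$ near $V_0q$ contribute to the limit. Near $\zeta q$, write $q'=\zeta(q+\xi/N)$ in local coordinates on the fibre, with $\xi\in{\mathbb R}^D$. The bound just obtained permits dominated convergence.

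The function $f'\circ\zeta$ has a single weight, and $\zeta$ commutes with $T^n$. If this weight differs from $\lambda$, then at $q'=\zeta q$ we have $\vartheta\notin2\pi{\mathbb Z}^M$ for almost every $\omega$, and the contribution tends to zero. If it equals $\lambda$, then $\Psi_N(\vartheta)\to(2\pi)^{M/2}e^{-|L\xi|^2/2}$, where
$$
(L\xi)_i=m\langle Y_{\lambda_i}(a_i),\dot z_l(\xi)\rangle
$$
and $\dot z_l$ is the differential of $z_l$ at $q'=q$.

The map $\xi\mapsto(\dot z_l(\xi))_l$ is injective on $\Omega$. The vectors $Y_{\lambda_i}(a_i)$ of one bundle span ${\mathfrak g}$ almost surely, by (\ref{indep}) and because $2p\geq\dim G$. So $L$ is injective on an open invariant set $\Omega_\lambda\subset\Omega$ of full measure. On $\Omega_\lambda$, the integral of $(2\pi)^{M/2}e^{-|L\xi|^2/2}$ over the tangent space of the fibre, with the density of $\nu_q$ at $q$, is a positive continuous invariant function ${\mathsf w}_\lambda$. For $u$ supported in $\Omega_\lambda$ we obtain
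\begin{equation}
\label{limit}
\lim_{N\to\infty}\langle w_N,f'\rangle=\sum_{\zeta\in V_0}\int k_t(q,q)\,{\mathsf w}_\lambda\,u\;\overline{(f'\circ\zeta)_\lambda}\;d\nu.
\end{equation}

By (\ref{bounded}), formula (\ref{limit}) extends to all $f'\in\ran\Pi$. Take $f'=f$. The left side is zero and $f\circ\zeta=f$, so $\int k_t(q,q){\mathsf w}_\lambda u\overline{f_\lambda}\,d\nu=0$ for all such $u$. Hence $k_t(q,q)f_\lambda=0$ almost everywhere. The components $f_\lambda$ with some $\lambda_i=0$ vanish because $f\in\ran\Pi$. \qed

\subsection{The proof of Lemma~\ref{l.sep}}
The functions $F(e)$ are ${\mathcal S}$-invariant. Let ${\mathcal B}$ be the $\sigma$-algebra that they generate.

\medskip
{\it Step 1: passage to nonseparating curves.} Put $\tilde F(a)=\min_yF([a,y])$. This is a continuous $\Aut(G)$-invariant function on $\bar G=G/Z$. It is nonconstant by Lemma~\ref{l.B}(a).

The infimum of the functions $F(\varphi e)$ over $\varphi\in\Mod(\Sigma\setminus x_1)$ is at least $\tilde F(x_1)$. By Lemma~\ref{l.erg} it is a function of $\theta(x_1)$. The law of $(x_1,y_1)$ is equivalent to Haar measure, so this infimum equals $\tilde F(x_1)$ almost everywhere. Thus $\tilde F(\gamma)$ is ${\mathcal B}$-measurable for every nonseparating $\gamma$.

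It now suffices to find a set $X_0$ of full measure with the following property: if $\rho,\rho'\in X_0$ and
\begin{equation}
\label{same}
\tilde F(\rho(\gamma))=\tilde F(\rho'(\gamma))\qquad\text{for all nonseparating }\gamma,
\end{equation}
then the images of $\rho$ and $\rho'$ in $\bar G$ differ by an automorphism. Indeed, $\rho'$ then lies in ${\mathcal S}\rho$, so countably many ${\mathcal B}$-measurable functions separate the points of $X_0/{\mathcal S}$.

\medskip
{\it Step 2: the set $X_0$.} Choose regular elements whose Cartan subalgebras span ${\mathfrak g}$. The product of their maximal tori contains a neighbourhood of the identity, and this persists under small perturbations. Repeating the list, we get a number $\ell\geq2$ and a nonempty open conjugation invariant set ${\mathcal U}$ of regular $\ell$-tuples for which the product of the maximal tori is all of $G$.

Take $J=2\dim G+2$ disjoint subsurfaces $\Sigma_1,\dots,\Sigma_J$, each of genus $\ell$ with one boundary curve. This is possible for $g\geq J\ell+g_1$. In each $\Sigma_k$ take one nonseparating curve in each handle, and call these $\ell$ disjoint curves the $k$-th {\it block}. Take a simple closed curve $b$ that passes through each $\Sigma_k$ in a single arc and crosses every curve of the block once. Join these curves to a base point along $b$. By (\ref{dens}) their joint law is equivalent to Haar measure.

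Let $X_0$ be the set of $\rho$ with two properties. First, for every $\Gamma$-translate of this configuration, the value of $\rho$ on each curve of a block generates a dense subgroup of a maximal torus, and the values on each block generate a dense subgroup of $G$. Second, for at least one translate, the values on every block belong to ${\mathcal U}$. By ergodicity, $X_0$ has full measure.

Let $\rho,\rho'\in X_0$ satisfy (\ref{same}), and use a translate for which all blocks of $\rho$ lie in ${\mathcal U}$. Put $\eta=(\rho,\rho'):\pi\to\bar G\times\bar G$. For the $i$-th curve crossed by $b$, let $\mathbb{T}_i$ be the identity component of the closure of the group generated by its image under $\eta$. This torus projects onto a maximal torus in each factor. By (\ref{twist}), (\ref{same}) and continuity,
\begin{equation}
\label{fill}
\tilde F(x)=\tilde F(y)\qquad\text{for all }(x,y)\in\mathbb{T}_1\mathbb{T}_2\cdots\mathbb{T}_{J\ell}\,\eta(b).
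\end{equation}
The tori of one block generate a connected group that projects onto both factors. By Goursat's lemma, it is either $\bar G\times\bar G$ or the graph of an automorphism.

\medskip
{\it Step 3: some block generates a graph.} Suppose not. Consider the Zariski closures of the products $\mathbb{T}_{\ell+1}\cdots\mathbb{T}_i$. They are irreducible and increase with $i$, so they change at most $2\dim G$ times. Hence they are constant along an entire block. That closure is invariant under right multiplication by the tori of the block, so it equals $\bar G\times\bar G$. It follows that the semialgebraic set $\mathbb{T}_{\ell+1}\cdots\mathbb{T}_{J\ell}\,\eta(b)$ has interior points. In particular it contains a set $\{x\}\times O$ with $O$ open and nonempty.

For any $x_0\in\bar G$, the product of the tori of the first block contains a pair $(x_0x^{-1},y_0)$. By (\ref{fill}), $\tilde F=\tilde F(x_0)$ on $y_0O$. So every nonempty level set of $\tilde F$ has interior points, and $\tilde F$ takes only countably many values. This is impossible for a nonconstant continuous function on a connected group.

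\medskip
{\it Step 4: $\eta(\pi)$ lies in a graph.} Let the $k$-th block generate the graph of $\sigma$, where we now take the base point at the start of the arc $b\cap\Sigma_k$. By the choice of ${\mathcal U}$, the product of the tori of the block is the whole graph.

Close up the arc $b\cap\Sigma_k$ by any simple arc outside $\Sigma_k$. This gives a nonseparating curve $b'$. Twisting it about the block, we obtain
$$
\tilde F(x\rho(b'))=\tilde F(\sigma(x)\rho'(b'))=\tilde F\big(x\,\sigma^{-1}(\rho'(b'))\big)\qquad\text{for all }x\in\bar G.
$$
The translations that preserve the nonconstant class function $\tilde F$ form a proper normal subgroup of the simple group $\bar G$. So $\eta(b')$ lies in the graph. The closing arc can be parallel to the boundary, or it can represent any standard generator of $\pi_1(\Sigma\setminus\Sigma_k)$ or the inverse of that generator. Hence $\eta$ maps $\pi_1(\Sigma\setminus\Sigma_k)$ into a graph.

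Any other block $k'$ lies in $\Sigma\setminus\Sigma_k$, so it generates a graph too. By the same argument, $\eta$ maps $\pi_1(\Sigma\setminus\Sigma_{k'})$ into a graph. The two subsurfaces cover $\Sigma$. Their intersection is connected and contains a third block, on which $\rho$ has dense image. With a base point in the intersection, the two graphs therefore coincide. By van Kampen's theorem, this graph contains $\eta(\pi)$. \qed

\end{document}
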